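\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theomain}{Theorem}
\renewcommand{\thetheomain}{\Alph{theomain}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\deck}{\mathsf{T}}
\newcommand{\dive}{\operatorname{div}}

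\title{Conservative $C^1$ models for systems of finite positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every ergodic automorphism whose entropy is positive and finite is isomorphic to a $C^1$ diffeomorphism of the torus $\T^{27}$ preserving Lebesgue measure. In positive entropy, this solves von Neumann's realization problem in class $C^1$: finiteness of entropy is the only obstruction.

An extension of the system is first encoded on an invariant Cantor set of large volume. A skew product construction then absorbs the complement of this set. Finally a random change of time turns all auxiliary factors into a Bernoulli shift, which the weak Pinsker theorem makes harmless.
\end{abstract}

\tableofcontents

\section{Introduction}

Von Neumann \cite{vN32} asked whether the abstract systems of ergodic theory can be represented by differentiable ones. In its usual form, the question is whether a given ergodic automorphism of a Lebesgue space is isomorphic to a diffeomorphism of a closed manifold preserving a smooth volume. Kushnirenko \cite{Kus65} proved that the entropy must be finite, and this holds already in class $C^1$.

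The answer can be expected to depend on regularity. For hyperbolic maps, the measurable dynamics is usually identified by viewing the map as an extension of an expanding one and lifting its properties. Kloeckner \cite{Klo} developed this method in a general setting, for moduli of continuity far weaker than H\"older ones. He also observed, using \cite{CQ01}, that the classical picture breaks down in class $C^1$, where a hyperbolic attractor may have a physical measure and no SRB measure. Bowen's horseshoe of positive measure \cite{Bow75} and Quas' non-ergodic expanding maps \cite{Qua96} are earlier signs of this breakdown. We determine how far it goes for conservative diffeomorphisms of positive entropy.

\subsection{Main result}

\begin{theomain}\label{theo:main}
Every ergodic automorphism of a Lebesgue space with finite positive entropy is isomorphic to $(\T^{27},\mathrm{Leb},f)$ for some $C^1$ diffeomorphism $f$ preserving Lebesgue measure.
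\end{theomain}

\begin{corollary}\label{coro:main}
\begin{enumerate}
\item An ergodic automorphism of positive entropy has a volume-preserving $C^1$ model on a closed manifold if and only if its entropy is finite. In particular every non-trivial K-automorphism of finite entropy has one.
\item Every ergodic automorphism of zero entropy is the Pinsker factor, and a direct factor, of an ergodic Lebesgue-preserving $C^1$ diffeomorphism of $\T^{27}$.
\end{enumerate}
\end{corollary}

The general realization theorems we know of each give up one requirement. Lind and Thouvenot \cite{LT77} realize finite entropy systems by Lebesgue-preserving \emph{homeomorphisms} of $\T^2$, or by toral automorphisms with a possibly \emph{singular} measure; see also \cite{QS16}. Arnoux, Ornstein and Weiss \cite{AOW85} obtain smooth models on \emph{non-compact} surfaces. With a smooth volume on a closed manifold, particular families have been realized, by the method of Anosov and Katok \cite{AK70,FW22} in zero entropy, and in \cite{Kat79,Kat80,GK} in positive entropy. In the other direction, the preprint \cite{Ope26} constructs a zero entropy system with no $C^\infty$ volume-preserving model.

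Theorem \ref{theo:main} does not cover zero entropy systems themselves. The dimension has not been optimized, and we claim neither hyperbolicity nor any modulus of continuity for $Df$.

\subsection{Further main results: Cantor models and filling}

An \emph{isotopy} will be a divergence-free $C^1$ vector field $V_t$, $t\in[0,1]$, of finite \emph{length} $\int\|V_t\|_{C^1}\,dt$. Its time-one map is its \emph{end map}. On $\T^d$ we single out the first coordinate $x_1$. An isotopy is \emph{balanced} if its first component $V^1_t$ has zero mean for all $t$, and its \emph{drift} is $\int\sup_{|x_1|\le1/4}|V^1_t|\,dt$. The end map $g$ has a preferred lift $\tilde g$ to $\R\times\T^{d-1}$, which moves $x_1$ by at most one plus twice the drift. We write $\deck$ for the deck transformation $x_1\mapsto x_1+1$. An isotopy is \emph{regular} if $t\mapsto V_t\in C^1$ is smooth and vanishes near $0$ and $1$. A \emph{box} is a diffeomorphic image of a closed cube.

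\begin{definition}
Let $g_0$ be a homeomorphism of a compact metric space $K_0$ preserving a probability $\mu_0$, and let $w:K_0\to\{-1,0,1\}$ be continuous with zero mean. A \emph{tame model} of $(g_0,w)$ is a regular balanced isotopy of $\T^d$ with drift at most $3$ and end map $g$, together with an embedding $\iota:K_0\times\Sigma\to(0,1)\times\T^{d-1}$. Here $\Sigma$ is a countable product of finite sets with uniform measures, and the image $K$ of $\iota$ must satisfy:
\begin{itemize}
\item[(T1)] $K$ has volume greater than $0.99$, $\iota$ sends the product measure to the normalized volume of $K$, and $\tilde g\iota(k,\varsigma)=\deck^{w(k)}\iota(g_0k,\varsigma)$;
\item[(T2)] for all large $\ell$, $K$ is covered by disjoint boxes of diameter at most $2^{-\ell}$ whose traces on $K$ are $2^{-10^5\ell}$-separated;
\item[(T3)] changing finitely many coordinates of $\varsigma$ is locally the restriction of a smooth map preserving volume and orientation.
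\end{itemize}
\end{definition}

Logarithms and entropies are in base $2$.

\begin{theomain}\label{theo:cantor}
Let $W$ be an ergodic automorphism of entropy at most $4$ having two independent fair coin processes as a factor, and let $w$ be the difference of the coins at time $0$. There are a Bernoulli shift $I$, an odometer $O$, and a system $(K_0,g_0,\mu_0)$ of entropy at most $7$ with factor maps $W\times I\times O\to K_0\to W$ composing to the projection, such that $(g_0,w)$ has a tame model in $\T^{15}$.
\end{theomain}

\begin{definition}
Given a function $\Theta$, an automorphism $\cR$ is \emph{$\Theta$-cyclic} if there are measurable maps $\xi_j$ to $\Z/p_j\Z$, with $p_j>1$ prime to $j!$, such that every measurable set is a limit of $\xi_j$-measurable sets, and the probability that $\xi_j\circ\cR^t=\xi_j+t$ for all $0\le t\le\Theta(p_j)$ tends to $1$.
\end{definition}

\begin{theomain}\label{theo:fill}
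Assume that $(g_0,w)$ has a tame model in $\T^d$, and fix $\Theta$. There are a $\Theta$-cyclic automorphism $\cR$ and a balanced isotopy of $\T^{d+10}$, with drift bounded in terms of $d$ only, whose end map $G$ is isomorphic, for Lebesgue measure, to $g_0\times\cR$. The isomorphism lifts to one which sends $\tilde G$ to $(k,o,n)\mapsto(g_0k,\cR o,n+w(k))$ and $\deck$ to $n\mapsto n+1$.
\end{theomain}

\subsection{Ideas of the proofs and their sources}

In Theorem \ref{theo:cantor} the binary digits of a point store, at depth about $2^n$, a compressed window of length about $2^n$ of the process. Such encodings go back to Moore \cite{Moo91}. Updating level $n$ by brute force costs a $C^1$ length $2^n$ every $2^n$ steps, which is not summable in $n$. We split each update in two. One part moves few digits, their number being measured by the drop of entropy at that level. The other part consists of additions, and is made almost free by a hyperbolic motion shared by all levels.

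We use Bene\v{s} networks \cite{Ben65} and Feistel rounds \cite{LR88}. Computing with a register of unknown content, and restoring it afterwards, is an idea of \cite{BC92,BCKLS14}. Exchanging contracted and expanded directions by small rotations is the mechanism of Ma\~n\'e and Bochi \cite{Boc02}. The base dynamics in Theorem \ref{theo:fill} is built by the method of \cite{AK70}. The last step rests on Austin's weak Pinsker theorem \cite{Aus18} and Thouvenot's relative theory \cite{Tho75}.

\subsection{Organization of the article}

Section \ref{sec:prelim} gathers geometric tools and the ergodic theorems we quote. Theorem \ref{theo:cantor} is proved in Sections \ref{sec:circuit} (combinatorics) and \ref{sec:machine} (geometry). Theorem \ref{theo:fill} is proved in Sections \ref{sec:programs} and \ref{sec:fill}, which are independent of the previous two. Section \ref{sec:proofs} deduces Theorem \ref{theo:main} and Corollary \ref{coro:main}.

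\section{Preliminaries}\label{sec:prelim}

We write $|A|$ for a volume or a cardinality. Constants $C$ depend only on the dimension and may change at each occurrence.

\subsection{Extending conservative embeddings}\label{sec:extension}

The following classical fact combines the isotopy extension theorem with Moser's theorem \cite{Mos65,Kry71}.

\begin{lemma}\label{lemm:ext}
Let $M$ be a connected manifold of dimension at least $2$ with a volume form. A smooth embedding into $M$ of finitely many disjoint boxes of $M$, preserving the form, extends to the end map of a smooth compactly supported isotopy. The homotopy class of the path followed by each box can be prescribed. Moreover, finitely many boxes embed in this way into any connected open set whose volume exceeds their total volume.
\end{lemma}

On a box, a divergence-free field is the divergence of an antisymmetric tensor, and we cut off the field by cutting off the tensor. We also use \emph{quarter-turns}. There is an area-preserving flow supported in a square, with derivatives polynomial in $N$, whose time-one map is the rotation by $\pi/2$ outside a rim of relative width $1/N$: flow for a quarter of the period along convex curves with fourfold symmetry. By composing half-turns of a domino and of its two squares, and cutting off in the other directions, one exchanges two adjacent cubes by translations, outside such rims, with length $N^C$ and support in their union.

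\subsection{Working in stretched frames}\label{sec:frames}

Let $d\ge7$ and $D_t=\operatorname{diag}(2^t,2^{-t},1,\dots,1)$.

\begin{lemma}\label{lemm:frames}
There is a smooth compactly supported volume-preserving flow $\Phi^t$ of $\R^d$ such that the maps $J_t=\Phi^tD_t^{-1}$, restricted to $D_t[-2,2]^d$, have first and second derivatives bounded independently of $t$.
\end{lemma}

\begin{proof}
The mapping torus of a hyperbolic automorphism of $\T^2$ with positive eigenvalues is parallelizable, so it embeds in $\R^d$ with trivial normal bundle. Reparametrizing one normal coordinate makes the volume a product in a tubular neighborhood. Extend the suspension flow with a cut-off in the normal variables. Let $J$ be the covering chart given by the two eigendirections, the flow time and the normal coordinates. After rescaling time, $\Phi^tJD_t^{-1}$ is periodic in $t$ and lattice-periodic in the first two variables, so its derivatives are bounded. Rescale space and conjugate, using Lemma \ref{lemm:ext}, so that $J=\Id$ on $[-2,2]^d$.
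\end{proof}

If $X$ is a field supported in $D_t(-2,2)^d$, then $\Phi^{-t}\exp((J_t)_*X)\Phi^t=D_t^{-1}\exp(X)D_t$. We call this a step performed \emph{in the frame} $t$. A succession of steps $X_i$ in frames $t_i$, starting and ending with the frame $0$, is therefore the end map of an isotopy of length at most $C\sum(\|X_i\|_{C^1}+|t_{i+1}-t_i|)$. This applies in any coordinate plane and at any smaller scale.

\subsection{Permuting cells}\label{sec:cells}

Consider a grid of mesh $s$ and a multiple $N$ of $4$. The \emph{$N$-core} of a cell is the set of its points all of whose coordinates are at distance at least $s/N$ from $s\Z$ and at least $s/N^2$ from $(s/N)\Z$. It misses a proportion $O(1/N)$ of the cell. A \emph{block} is a cube of side $2^ms$ made of cells.

\begin{lemma}\label{lemm:perm}
Let $d\ge7$. Every permutation of the cells of a block is realized, by translations on the $N$-cores, by an isotopy of length at most $Cm+N^C$ supported within distance $C2^ms$ of the block. The end map is supported within distance $Cs$ of the block and fixes all other cores.

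The isotopy consists of boundedly many runs of rescaled copies of $\Phi$, which do not depend on the permutation, interrupted by at most $Cm+N^C$ autonomous steps with $|X|\le Cs$ and $|DX|\le C$.
\end{lemma}

The point is that the coefficient of $m$ does not depend on $N$. Many blocks of a common grid can be treated at once, in boundedly many sparse classes.

\begin{proof}
Let the block be $[0,1]^d$. By K\"onig's edge-coloring theorem, a permutation is a product of $2d-1$ permutations each changing a single index. Each of these is a product of two involutions of the same kind. So we consider an involution $\pi$ changing only the first index.

First work in the plane, and mark in each cell the concentric square of side $s/4$. For integers $|t|\le m$, label the cells of $D_t[0,1]^2$ by binary words of length $2m$: the first $m+t$ letters give the column and the others, read backwards, the row. The map $D_1$ sends each vertical domino to a horizontal one. Inside the latter, one of two fixed isotopies restores the shape of the two marked squares and centers them in the two cells, in either order. Passing between the frames $t$ and $t+1$ can thus flip the letter $m+t+1$ as an arbitrary function of the others. Running through the frames $0,-m,m,-m,0$ gives a Bene\v{s} network, which realizes every permutation. After a translation of the construction, the marked square may be any one of the $16$ subsquares of side $s/4$.

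Fix one subsquare and one class modulo $3$ of the indices $(i_3,\dots,i_d)$. For each such index choose a planar permutation sending the pairs of $\pi$ to adjacent cells. Multiply its steps by a function of $(x_3,\dots,x_d)$ equal to $1$ on the corresponding cell and supported within distance $s$. This gives a map $g$ of length $Cm$ which preserves $x_3,\dots,x_d$ and translates the columns over the marked squares.

Call \emph{floor} the set where $x_d\bmod s\le s/N$. Two paired columns, now in adjacent cells, are connected through the floor. Subdivide into cubes of side $s/N$. By $N^C$ exchanges of adjacent cubes we get a map $h$, supported in the columns and the floor, which exchanges the parts of the cores lying in paired columns. Since $g$ preserves the floor, $g^{-1}hg$ is supported in the original columns and the floor. It acts as $\pi$ on the cores in these columns and fixes all other core points. Repeat for the $16\cdot3^{d-2}$ choices.
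\end{proof}

\subsection{Results from ergodic theory}\label{sec:ergodic}

We use Ornstein's theory \cite{Orn74}: very weak Bernoulli processes, and increasing limits of Bernoulli factors, are Bernoulli, and entropy classifies Bernoulli shifts. We also use the following, for ergodic systems of finite entropy.
\begin{itemize}
\item[(E1)] For every $\varepsilon>0$, a system is the product of a Bernoulli shift and a system of entropy less than $\varepsilon$ \cite{Aus18}.
\item[(E2)] Given a factor, any i.i.d.\ process whose entropy is at most the relative entropy is realized by a factor independent of it \cite{Tho75}.
\item[(E3)] If $B$ is Bernoulli, a factor of $Z\times B$ containing $Z$ is the product of $Z$ and a possibly trivial Bernoulli shift \cite{Tho75}.
\end{itemize}
In (E3), $B$ may have infinite entropy: finite partitions are approximated within finite entropy factors of $B$, and relatively finitely determined partitions form a closed set.

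\section{A reversible circuit}\label{sec:circuit}

This section relies on Subsection \ref{sec:ergodic} only. Let $W$ be as in Theorem \ref{theo:cantor}. After multiplying it by a Bernoulli shift, we assume that its entropy is $4$.

\subsection{A generator with uniform weights}

By (E2), the coins are part of a uniform i.i.d.\ process $\omega$ on $16$ symbols, over which $W$ has zero relative entropy. A word is \emph{allowed} if it has positive probability.

\begin{lemma}\label{lemm:generator}
There is a binary process $\beta$ such that $(\omega,\beta)$ generates $W$ and each $\omega$-word of length $n$ has at most $2^{o(n)}$ allowed completions.
\end{lemma}

\begin{proof}
Cut the orbits, measurably in $\omega$, into $i$-blocks. The $0$-blocks are single sites, $L_0=1$, and each $i$-block is a union of $(i-1)$-blocks with length in $[L_i,3L_i]$. The \emph{name} of a block is its name for a fixed finite generator, together with the positions of all its sub-blocks. Take $L_i$ large. The Shannon--McMillan--Breiman theorem and the usual covering argument give, for each $\omega$-word, a list of at most $2^{L_i/4L_{i-1}}$ names, such that the $i$-blocks with unlisted name cover measure less than $2^{-i}$.

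In an $i$-block, take the first sites of the $(i-1)$-blocks, except the first of them. If this block and all larger blocks containing it have listed names, write there the rank of its name. Otherwise write zeros. This defines $\beta$, and $(\omega,\beta)$ generates by the Borel--Cantelli lemma. Given $\omega$ on an $i$-block, $\beta$ off the first site is either zero or determined by a listed name. The positions of the $i$-blocks cost $O(\log L_i/L_i)$ bits per site, and the count follows.
\end{proof}

Let $\nu$ be the law of $(\omega,\beta)$. Let $\nu_i$ be the law of a concatenation, with random phase, of independent words of length $i$, in which $\omega$ is uniform and $\beta$ is, with equal probabilities, uniform among allowed completions or among all completions. Put $p=\nu+\sum_{i\ge1}2^{-i}\nu_i$ on allowed words and $p=0$ on the others. For allowed words $a$ of length $n$,
\begin{equation}\label{eq:weights}
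-(4+o(1))n\le\log p(a)\le1-4n .
\end{equation}
The weights are \emph{subconsistent}: the extensions of a word on either side have total weight at most that of the word. The total weight of the words of length $n$ tends to $1$, since a $\nu_i$-typical sequence contains a forbidden word.

\subsection{Routings}

Let $V=\bar V\times A\times J$, where $A$ and $J$ are cyclic $2$-groups and $\bar V$ is a product of one or two of them. We write its elements $(\bar v,c,j)$. A \emph{scrambler} adds to $\bar v$ a function of $(c,j)$, and then adds to $(c,j)$ a function of the new $\bar v$. A \emph{routing} is a permutation $\Psi'\sigma_3\sigma_2\sigma_1\Psi^{-1}$, where $\Psi,\Psi'$ are scramblers, $\sigma_1,\sigma_3$ change only $c$, and $\sigma_2$ changes only the last $m(c)$ binary digits of $j$. Its \emph{cost} at $v$ is the value $m(c)$ met by $v$.

\begin{lemma}\label{lemm:gate}
Let $n$ be large, $|J|=2^{2^n}$, $|A|=2^{10n}$, $|\bar V|\ge|J|^4$ and $|V|\le|J|^{20}$. Let $(\rho_s)$ be at most $|J|^{20}$ doubly substochastic matrices on $V$ with entries at most $|J|^{1/2}/|V|$. Let $U$ be a set of $2^{10n}|V|$ \emph{seeds}. There are routings $\pi_{s,u}$, $u\in U$, whose scramblers do not depend on $s$, such that for all $s,v,v'$ at least
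\[\big\lceil(1-Cn^{-2})\,|U|\,\rho_s(v,v')\big\rceil\]
seeds give $\pi_{s,u}(v)=v'$ with cost at most $\log^+(|V|\rho_s(v,v'))+10n+1$.
\end{lemma}

\begin{proof}
Let $\delta=n^{-2}$ and replace $\rho=\rho_s$ by $(1-\delta)\rho+\delta/|V|$. We construct a random routing sending $v$ to $v'$, at the stated cost, with probability at least $(1-C\delta)\rho(v,v')$. Among $|U|$ independent copies the expected number of successes is then at least $2^{9n}$. Chernoff's inequality and a union bound over $(s,v,v')$ conclude.

Give the pair $(v,v')$ the \emph{class} $m=\lceil\log^+(|V|\rho(v,v'))\rceil+10n$. There are at most $2^n$ classes. Let $\rho_m$ be the restriction of $\rho$ to class $m$ and put
\[\alpha_m(v)=(1-\delta)\sum_{v'}\rho_m(v,v')+\delta2^{-n},\qquad \beta_m(v')=(1-\delta)\sum_{v}\rho_m(v,v')+\delta2^{-n}.\]
These functions have the same mean $\gamma_m$, and their sums over $m$ are at most $1$. Choose disjoint sets $A_m\subset A$ of size $\lfloor\gamma_m|A|\rfloor$ and set $m(c)=m$ on $A_m$.

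Draw the four functions defining $\Psi,\Psi'$ uniformly. In a fiber $\{\bar v\}\times A\times J$, each entry has an input value, its image by $\Psi$, and an output value, its image by $\Psi'$. Assume for now that all these values are independent and uniform.

Each input of value $v$ independently draws the class $m$ with probability $(1-\delta)\alpha_m(v)$, and otherwise no class. In a column $A\times\{j\}$, let $\sigma_1$ place the inputs of class $m$ at random in the slots $A_m\times\{j\}$, provided all classes fit; if not, the slots of the column are declared empty. By Chebyshev's inequality they fit with probability at least $1-\delta$, even given one entry. So a slot of class $m$ holds the value $v$ with probability between $1-C\delta$ and $1$ times $\alpha_m(v)/(\gamma_m|V|)$, independently for different $j$. Define $\sigma_3^{-1}$ likewise from the outputs and $\beta_m$.

Fix $c\in A_m$ and all but the last $m$ digits of $j$. On these $2^m$ slots consider the matrix with entry
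\[(1-\delta)^2\,2^{-m}\,\frac{\gamma_m|V|\rho_m(v,v')}{\alpha_m(v)\beta_m(v')}\]
between an input slot holding $v$ and an output slot holding $v'$, and $0$ at empty slots. The entries are at most $2^{-7n}$. Given its own slot, a row or column sum has mean at most $1-\delta$. Erase the rows and columns with sum greater than $1$. Given two slots, their entry survives with probability at least $1-\delta$. Complete the matrix to a doubly stochastic one and draw $\sigma_2$ from it by Birkhoff's theorem.

Over all fibers there are at least $(1-\delta)\gamma_m|V|2^m$ such pairs of slots. The expected number of inputs $v$ matched in class $m$ with an output $v'$ is thus at least
\[(1-C\delta)\,\gamma_m|V|2^m\cdot\frac{\alpha_m(v)\beta_m(v')}{\gamma_m^2|V|^2}\cdot2^{-m}\frac{\gamma_m|V|\rho_m(v,v')}{\alpha_m(v)\beta_m(v')}=(1-C\delta)\rho_m(v,v').\]

For the true scramblers each value is uniform. Given one input and one output value, the other values of the fiber are independent and uniform, up to a total variation $O(|A\times J|^2/|\bar V|)$ due to collisions in the first coordinate. The above expectation changes by $O(|A\times J|^3/|\bar V||V|)$, which is less than $\delta\rho(v,v')$. As $v$ now occurs exactly once, this expectation is the required probability.
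\end{proof}

\subsection{Construction of the circuit}

Fix a large $n_0$. The circuit has binary registers $b_n,u_n$ for $n\ge n_0$, whose lengths are $6\cdot2^{n_0}$ for $b_{n_0}$, then $|u_n|=|b_n|+10n$ and $|b_{n+1}|=|b_n|+|u_n|+10n$. Those of level $n$ lie between $6\cdot2^n$ and $7\cdot2^n$. We split $b_n$ into three fields $(\bar b,c,j)$ as in Lemma \ref{lemm:gate}. The \emph{gates of level $n$} occur at the odd multiples of $2^{n-1}$. They are, alternately,
\[b_n\leftarrow\pi_{s,u_n}(b_n)\qquad\text{and}\qquad(b_n,u_n)\leftarrow\pi'_{s,b_{n+1}}(b_n,u_n),\]
where $s$ is the content of all registers of lower level. In the second case $u_n$ is part of $\bar V$.

The routings are chosen by induction. \emph{Stage $i$} consists of the first $i+1$ registers in the order $b_{n_0},u_{n_0},b_{n_0+1},\dots$, and $S_i$ is its set of states. A gate is \emph{open} at this stage if it acts on these registers but its seed is not among them. Open gates change a fixed factor $V_i$ of $S_i$, namely $b_n$ or $(b_n,u_n)$. They cut time into intervals, during which the state evolves by permutations already chosen. A \emph{path} is an evolution over $k$ consecutive intervals, with arbitrary jumps of the $V_i$ component between them. There are $|S_i||V_i|^{k-1}$ such paths.

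Each interval of stage $i+1$ contains exactly one gate which ceases to be open. So a path of stage $i+1$ with $k$ intervals determines a path of stage $i$, with $2k$ intervals if the new register is $u_n$ and $k+1$ if it is $b_{n+1}$. By iteration it determines the gates \emph{under} it. We define subconsistent weights $p$ on paths, such that single states have weight at most $\theta_i/|S_i|$.

At stage $0$, code each word $a$ of length $2^{n_0}$ by $M_a=\lceil p(a)|S_0|/\theta_0\rceil$ values of $b_{n_0}$. This is possible with $\theta_0\ge1$ close to $1$. A path of code values spells a word. Its weight is the weight of this word divided by the numbers $M_a$ of its pieces. Other paths have weight $0$.

Given stage $i$, a path with two intervals is a triple $(s,v,v')$. The matrices $\rho_s(v,v')=p(s,v,v')|S_i|/\theta_i$ are doubly substochastic. Apply Lemma \ref{lemm:gate}, and for each triple designate exactly $M=\lceil(1-Cn^{-2})|U|\rho_s(v,v')\rceil$ of the seeds it provides. A path of stage $i+1$ has weight $0$ unless all its seeds are designated. Otherwise its weight is that of its projection divided by the numbers $M_\gamma$ of its newly closed gates $\gamma$. The required properties hold with $\theta_{i+1}=\theta_i/(1-Cn^{-2})$. Paths of positive weight are \emph{admissible}.

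It remains to check the bound on the entries of $\rho_s$. Let $\lambda$ be the logarithm of the weight of a path times the number of paths of the same length. Put $m_\gamma=\log M_\gamma-10n\ge-10n$ for a gate of level $n$, and $m_a=\log(M_a/|S_0|)\ge\log p(a)-1$ for a piece. Counting paths gives
\begin{equation}\label{eq:lambda}
\lambda=\log p(\text{word})-\sum m_a-\sum m_\gamma,
\end{equation}
with sums over the pieces and gates under the path. By \eqref{eq:weights}, $\lambda$ is at most $\varepsilon$ times the length of the word, where $\varepsilon\to0$ as $n_0\to\infty$. The word under a triple of level $n$ has length at most $6\cdot2^n$, and $|V_i|\rho_s\le2^\lambda$. So the lemma applies.

Fix any exponent $C_0$, and call $\log M_\gamma+n^{C_0}$ the \emph{load} of a gate of level $n$.

\begin{lemma}\label{lemm:load}
There are numbers $\varepsilon_k\searrow0$, with $\varepsilon_{n_0}$ arbitrarily small for large $n_0$, such that along any admissible evolution the gates with level in $[k,n]$ occurring in an interval of length $2^n$ have total load at most $\varepsilon_k2^n$.
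\end{lemma}

\begin{proof}
Consider an admissible path of the stage ending with $b_k$, whose word has length $L$. We claim that $\lambda\le o(1)L+C2^k$ as $k\to\infty$. A single state of this stage lies over $3\cdot2^r-2$ intervals of the stage ending with $b_{k-r}$. So if we select every third state of the path, their words are disjoint. Between two of them only $O(1)$ pieces and $O(1)$ gates of each level are left out. A selected state has $\lambda\le1$. By \eqref{eq:weights} and \eqref{eq:lambda}, the sum of the $m$'s under it is at least $-(4+o(1))$ times the length of its word. Adding these inequalities, and using $\log p\le1-4L$ for the whole word, proves the claim. For $k=n_0$ we already have $\lambda\le\varepsilon L$.

Call a gate \emph{heavy} if $M_\gamma>1$. For a heavy gate $m_\gamma\le\lambda(s,v,v')+1$. Let its level be $n'\ge2k$. By \eqref{eq:lambda} and the claim, this gate and the gates of level at least $k$ under its triple have total $m$, hence total load, at most $o(1)2^{n'}$ as $k\to\infty$. They include all gates with level in $[k,n')$ within time $2^{n'}$ of it. For $k=n_0$ the same holds for all $n'$, with a small constant.

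Select heavy gates by decreasing level, skipping those already accounted for. The intervals of length $2^{n'}$ centered at the selected gates are disjoint, which bounds the total load of heavy gates. The other gates contribute $O(2^n\sum_{n'\ge k}n'^{C_0}2^{-n'})$.
\end{proof}

Let $O$ be an odometer having the dyadic one as a factor. A point of $O$, called a \emph{phase}, determines the gate times. Let $K_0$ be the compact set of pairs formed by a phase and a state of all registers whose truncations are admissible. Let $g_0$ advance time by one unit.

\begin{proposition}\label{prop:core}
For large $n_0$, the set $K_0$ has measure greater than $0.999$ for the product of Haar and uniform measures. With the normalized restriction $\mu_0$, it has the entropy bound and the factor maps required in Theorem \ref{theo:cantor}, and $w$ is continuous on it.
\end{proposition}

\begin{proof}
Draw a phase and a $\nu$-distributed sequence. Then draw code values and designated seeds uniformly, stage by stage, from i.i.d.\ variables. This gives an invariant probability on $K_0$ with the required factor maps. Since $\nu\le p$, its density is at most $\theta_\infty=\lim\theta_i$.

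By the formula for $M$, the proportion of admissible states of stage $i+1$ is at most $1/\theta_{i+1}$ times the total weight of words of some large length, plus $2^{-10n}$. So $K_0$ has measure at most $1/\theta_\infty$. The density is therefore exactly $\theta_\infty$ on $K_0$.

The sequence of values of $b_n$ and one initial state determine the evolution of all lower registers, so the entropy is at most $7$. Finally $w$ is read from $b_{n_0}$ and the phase.
\end{proof}

\section{Running the circuit on a Cantor set}\label{sec:machine}

We prove Theorem \ref{theo:cantor}, using Subsections \ref{sec:extension}--\ref{sec:cells}. The torus $\T^{15}$ is the product of the circle of $x_1$, a \emph{memory} $\T$, a \emph{processor} $\T^7$, two \emph{relays} $\T^2$ and a \emph{clock} $\T^2$. Put $l_n=2^{n+3}$, and let $N_n$ be the power of $2$ in $[n^2,2n^2)$. All levels start at $n_0$.

\subsection{Relays and clock}

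It is cheap, in the $C^1$ norm, to change fine digits as a function of coarse ones. A relay provides, at every level at once, a register which is alternately very coarse and very fine.

Let $h_n=2^{-2l_n}$ and $e_n=2^{-1000l_n}$, so that $e_{n+1}=e_n^2$. The \emph{$n$-tiles} are the grid rectangles of width $e_nh_n$ and height $h_n$. The \emph{center} of an $n$-tile is obtained by removing a rim of relative width $1/N_n$. A tile is \emph{good} if it lies in the centers of the coarser tiles containing it. Let $\sF_{n_0}$ be the affine quarter-turn of the centers of the $n_0$-tiles. Let $\sR_n$ be the quarter-turn, with rim $1/N_{n+1}$, of all grid squares of side $e_nh_{n+1}$, and put
\[\sF_{n+1}=\sF_n^{-1}\sR_n\sF_n .\]
The quarter-turn of an $n$-tile maps $(n+1)$-tiles to these squares. By induction, $\sF_n$ is the affine quarter-turn on the center of each good $n$-tile.

We spread these maps over time. Let the word $\sW_{n_0}^\pm$ be the single step $\sF_{n_0}^{\pm1}$. Let $\sW_{n+1}^\pm$ consist of $\sW_n^+$, then $\sR_n^{\pm1}$, then $\sW_n^-$, where $\sR_n^{\pm1}$ takes no time of its own. We modify this rule at the \emph{gaps} $[m,3m/2)$, $m\ge n_0$, with $m=4^i$ for one relay and $m=2\cdot4^i$ for the other. To $\sW_{3m/2}^\pm$ we append $2^{m/4}$ idle loops $\sW_m^+\sW_m^-$. If this is the last gap ending at or before $n$, then $\sW_n^+$ ends with these loops, and we perform an equal part of the flow $\sR_n^{\pm1}$ after each of them. These parts have exponentially small $C^1$ norm in $n$.

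The duration $\mathsf q_n$ of $\sW_n^\pm$ is at most $2^{n-n_0+1}$. The limit of the words $\sW_n^+$ is a schedule whose steps of level at most $n$ have period dividing
\[T_n=2^{n^2}\prod_{k\le2n}\mathsf q_k\mathsf q'_k,\]
where the prime refers to the second relay. We take $O=\varprojlim\Z/T_n\Z$.

A relay starts from a \emph{home point}, which avoids rims of width $2/N_n$ at all levels. Its level $n$ register $\upsilon_n$ is the vertical rank of its $(n+1)$-tile in its $n$-tile, and has $2l_n$ digits. If $n$ is not in a gap, the schedule is a concatenation of words $\sW_{n+1}^\pm$. At the start of each, called a \emph{rest}, the point lies in its home $(n+1)$-tile. There, different values of $\upsilon_n$ are $2^{-5l_n}$-separated. Just after $\sR_n^{\pm1}$, at a \emph{peak}, it lies in the image of this tile by $\sF_n$. There, a horizontal translation by $e_nh_{n+1}$ changes $\upsilon_n$ by one, and commutes with all finer operations. Every level is outside the gaps of one of the relays, which we use for it.

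Along $\sW_n^\pm$, on the centers of good $n$-tiles, vertical vectors are stretched by at most $\exp(n^C)$ and all vectors by at most $\exp(n^C)/e_n$. This follows by induction: $\sF_n$ contracts vertical vectors by $e_n$, which compensates the stretching by the rest of $\sW_{n+1}^\pm$, and $\sR_n$ has length $n^C$. Hence, at every time, the steps of level less than $n$ send these centers to boxes of diameter less than $2^{-l_n}$ which are $2^{-2100l_n}$-separated. In particular the position is a continuous function of the phase and the home point.

The clock is a nested family of rotations. In each cell of generation $n-1$, seen as a square through an area-preserving chart, take action-angle coordinates on all but a proportion $O(1/N_n)$. Rotate by $1/T_n$, with a cut-off. Take as cells of generation $n$ slightly shrunk rectangles of a $T_n\times T_n$ grid in these coordinates. The charts have distortion $(n!)^C$, so the $n$-th rotation has $C^1$ norm at most $(n!)^C/T_n$. On the limit Cantor set we get the translation by $(1,1,\dots)$ of $\prod\Z/T_n\Z$, times an identity. This is $O$ times the identity of a product of finite sets. Different phases modulo $T_n$ are $2^{-n^4}$-separated.

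\subsection{Instructions}

Write $l=l_n$. The digits of rank in $(16l,32l]$ of the memory form four \emph{words} of $4l$ digits. Their last digits hold the fields $\bar b,c,j,u_n$. The digits of rank in $(128l,256l]$ of each processor coordinate form a word, and \emph{the processor word} of level $n$ is that of the first coordinate. The digits of $x_1$ are cut into words of length $l_n$.

All digits outside the fields are \emph{spare}. In each word we restrict the first $3\log N_n$ digits, discarding a proportion $O(1/N_n)$ of their values, so that the point stays inside the $N_n$-core with a relative margin $N_n^{-3}$. The spare digits, the home points and the static part of the clock form $\Sigma$. We use three instructions at level $n$.
\begin{itemize}
\item[(I1)] Add $2^i\phi$ to a memory word, where $i\le l$ and $|\phi|\le2^l$. The number $\phi$ may depend on the processor word and on the memory of levels $n$ and $n+1$, except for the digits of the target of weight at least $2^i$.
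\item[(I2)] Add to the processor word a number of size at most $2^l$ read from the memory.
\item[(I3)] Permute the values of the last $m$ digits of the processor word. The number $m$ and the permutation may depend on $s$ and on the memory of levels $n,n+1$; the permutation may also depend on the other digits of the word.
\end{itemize}
Instruction (I1) takes four translations. At a rest, subtract $2^i\upsilon_n$ from the target. At a peak, add $\phi$ to $\upsilon_n$. At a rest, add $2^i\upsilon_n$ to the target. At a peak, subtract $\phi$ from $\upsilon_n$. Instruction (I3) is Lemma \ref{lemm:perm} with $N=N_{n+1}$. The margins leave room for all these operations.

To add $a$ modulo $2^i$ to a field of $i$ digits, add $a$ to its word, then subtract $2^i$ if the new field is less than $a$. This gives the scramblers. To move a field $j$ into the last digits $y$ of the processor word, add $j$ to that word, replace the field by $j-(y+j)=-y$, and subtract $y$ from that word. Apply (I3) and undo the move. This gives $\sigma_1,\sigma_2,\sigma_3$. So a gate is a bounded number of instructions, and it restores all spare digits.

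A gate of level $n$ is given the $2^{n-20}$ time steps following its nominal time. They are divided equally among its instructions, and each share contains many rests and peaks. Two gates overlap only if their levels differ by at least $20$. During a gate of level $n$ the lower levels evolve reversibly and independently of it. So their current contents and the phase determine $s$, and their whole history since the gate began.

Instructions (I2) and (I3) wait whenever an instruction (I3) of lower level is unfinished. The isotopy of (I3) advances by a length at most $\eta_n$ per time step. Choose $n_0<n_1<\dots$ with $\varepsilon_{n_i}\le4^{-i}\varepsilon_{n_0}$, and put $\eta_n=2^{-i}$ for $n_i\le n<n_{i+1}$. The length of (I3) is at most $C$ times the load of the gate. By Lemma \ref{lemm:load}, levels up to $n$ occupy at most $C\varepsilon_{n_0}2^n$ steps in any interval of length $2^n$. So every instruction ends in time.

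A point of $K_0\times\Sigma$ now determines a point of $\T^{15}$, which defines $\iota$. The words hold the results of the instructions already due. The processor coordinates are moved further by the unfinished isotopies, the coarsest being applied last.

\subsection{The vector field}

We need separation estimates between points of $K$ at which a gate of level $n$ is under way. They are at distance at least $r_n=2^{-66l_n}$ if they differ in the phase modulo $T_n$, in the memory up to level $n+1$, or in a relay register or processor word of level at most $n-20$. They are at distance at least $2^{-260l_n}$ if they differ in a processor word of level at most $n$.

For the clock, memory and relays this was seen above. For the processor, suppose these agree and take the first level $k$ at which the digits differ. The two points have been moved by the same unfinished isotopies of levels at most $k$. These have distortion at most $2^{2l_k}$, and the cores were $2^{-257l_k}$-separated. The same estimates hold between the operations making up one time step.

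Suppose a compact subset of $\{0<x_1<1\}$ is divided into $r$-separated classes, each to be translated along an axis $x_i$, $i\ne1$, by an amount $|a|\le r^3$. The Hamiltonian field of $\sum a\,x_1\chi$ in the $(x_1,x_i)$ plane does this with $C^1$ norm $O(r)$, the $\chi$'s being cut-offs around the classes. This realizes all our translations:
\begin{center}
\begin{tabular}{lcc}
 & separation & amount\\
memory, at a rest & $2^{-5l}$ & $2^{-16l}$\\
processor & $2^{-66l}$ & $2^{-255l}$\\
relay, at a peak & $2^{-260l}$ & $2^{-1000l}$
\end{tabular}
\end{center}

For (I3), the data separated by $r_n$ determine whether level $n$ acts, and which autonomous field it applies. This field has gradient $O(\eta_n)$ and size at most $2^{-250l_n}$. It is supported inside processor cells of side $2^{-128l_n}$. Multiply it by a cut-off at scale $r_n/4$ around the corresponding class, with the processor variables frozen at the center of the cell, and sum over classes. We get a divergence-free field $X_n$ of $C^1$ norm $O(\eta_n)$. When a level $n'>n$ acts, level $n$ does not. So the $X_n$ have disjoint supports, and $\sum X_n$ is $C^1$.

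One time step of $g$ consists of:
\begin{itemize}
\item the relay steps, multiplied by functions of the clock;
\item the translations;
\item the flow of $\sum X_n$;
\item a shear $x_1\mapsto x_1+\psi$;
\item the clock rotations.
\end{itemize}
Here $\psi$ is a smooth function of the other coordinates, with zero mean and $|\psi|\le2$, which takes the value $w$ on the points coming from $K$. It exists because $w$ is locally constant with zero mean. The norms of the infinitely many factors decay faster than any power of $n$. So they can be concatenated into a regular isotopy. It is balanced, and has drift at most $3$.

The equivariance in (T1) holds by construction. For a given phase, $\iota$ is built level by level from permutations of digits and volume-preserving diffeomorphisms, so it preserves measure up to a constant. By Proposition \ref{prop:core}, $|K|\ge0.999\prod(1-C/N_n)>0.99$.

For (T2), take $n$ with $2\ell\le l_n<4\ell$. Use products of a clock cell of diameter about $2^{-2\ell}$, intervals for $x_1$ and for the memory up to level $n+1$, and the moved cores of a processor cell and of two tiles of level $n$. In the standard coordinates of such boxes, changing spare digits of low level is a translation, which gives (T3). This proves Theorem \ref{theo:cantor}.\qed

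\section{Correcting a complicated map}\label{sec:programs}

This section uses Subsections \ref{sec:extension}--\ref{sec:cells}. We fix a tame model. Outside $K$ its dynamics is unknown, and we prepare tools to cancel it.

Let $F=\T^d\times\T^7$, with second variable $\sigma$. Let $\cC\subset\T^7$ be the set of points lying in the $N_n$-cores of mesh $2^{-2^n}$ for all large $n$, starting from an index such that $|\cC|>0.99$. Its cylinders of a given generation are translates of one another. We write $\cC_I$ for the translate in a cell $I$. A \emph{parcel} is a union of sets $K_I\times\cC_I$ over cells of one generation, where $K_I$ is a finite disjoint union of translates of clopen subsets of $K$.

Fix sets $\cP_j=\T^d\times(\text{closed cube})$, strictly nested, with $|\cP_j|=2^{-j-2}$. In this section $\cP$ is one of them.

\subsection{Programs}

Let $\ell\to\infty$, all other data being fixed, and let $z$ be a parameter in a bounded domain of $\R^3$. A \emph{program} is a family of regular balanced isotopies $X=\ell X^0_t+X^1_{t,z}$ of $F$, smooth in $z$ and vanishing on $\cP$, of the following form. The \emph{skeleton} $X^0$ depends only on $\ell$ and the fixed data. It stays bounded in $C^\infty$, with $C^1$ norm in time and space at most $C$. The \emph{remainder} satisfies
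\[|DX^1|\le C\ell,\qquad|X^1|+|\partial_tX^1|=o(\ell),\qquad|\partial_zX^1|=o(1).\]
Programs can be reversed, and a bounded number of them can be concatenated. Any fixed regular balanced isotopy vanishing on $\cP$ is a remainder.

Lemma \ref{lemm:perm} gives a program when the block is fixed, the mesh lies between $2^{-C\ell}$ and $2^{-\ell}$, and $N\le(\log\ell)^3$. The runs of $\Phi$ form the skeleton. Each step interrupting a run is carried along by the flow during one unit of its time, and belongs to the remainder. When the block itself is smaller than $2^{-\ell}$, everything is a remainder. Steps of size $s$ may be cut off in $z$ at any scale larger than $\sqrt s$. So they can be chosen separately on small cubes of parameters, at the price of discarding thin rims of these cubes.

\subsection{Approximate realization}

\begin{lemma}\label{lemm:approx}
Fix $\delta>0$, and let $\ell'\le\ell$ be proportional to $\ell$. Let $(z,x)\mapsto(z,\Psi_zx)$ be an injective map defined on a union of dyadic cubes of side $2^{-\ell}$, with source and image outside $\cP$ and $C^4$ norm at most $2^{C\ell}$. Assume that each $\Psi_z$ preserves volume and orientation. Assume also that it comes with a lift whose $x_1$-displacement extends to a function on $F\setminus\cP$ with zero mean, bounded by $\ell'$.

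Then there is a program of drift at most $C\ell'$ whose lifted end map equals $\Psi$, outside a union of dyadic cubes of side $2^{-C\ell}$ and total volume at most $\delta$.
\end{lemma}

\begin{proof}
We use boundedly many scales $2^{-C\ell}$, each much smaller than the previous one. At each of them we discard rims of small relative width.

\emph{Linear parts.} On a cube of the first scale, let $L$ be the derivative of $(z,x)\mapsto(z,\Psi_zx)$ at the center. By Gaussian elimination, $L$ is a product of boundedly many shears. Each adds to a fiber coordinate at most $2^{C\ell}$ times another fiber or parameter coordinate. In a frame contracting the target coordinate by $2^{-C\ell}$, such a shear has slope less than $2^{-\ell}$. Tile the cube, seen in this frame, by smaller cubes, and apply in each the field of the shear, centered and cut off. By Subsection \ref{sec:frames} this is a remainder. The product is a map $P$ which preserves the cubes of the first scale, and is affine with linear part $L$ on most cubes of a second scale.

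\emph{Nonlinear parts.} Rescale one of these cubes, in the image of $P$, to unit size. Then $\Psi P^{-1}$ is $2^{-\ell}$-close in $C^3$ to a fiber translation, which can be taken in the lattice of a third scale. Join the quotient of these two maps to the identity linearly. Correct the first coordinate by integrating the Jacobian, so that the path preserves volume, and cut off its generator. This is again a remainder.

For each small cube of parameters we are left with an injective partial map on cells. Extend it to a permutation of the cells outside $\cP$. It comes with integers $k(c)$ which record the lift.

\emph{The permutation.} Fix a small block outside $\cP_0$, such that Lemma \ref{lemm:perm} for it acts in $\{|x_1-\frac12|<\frac14\}\setminus\cP_0$. Divide most of $F\setminus\cP$ into fixed cubes avoiding $\{x_1=0\}$. Group them into $C$ parts, any two of which fit in the block. A permutation is a product of boundedly many permutations involving two parts. For each of these, bring the two parts into the block by a fixed isotopy (Lemma \ref{lemm:ext}), apply Lemma \ref{lemm:perm}, and bring them back. Nothing crosses $\{x_1=0\}$.

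\emph{The lift.} By the hypothesis on displacements, $k$ can be extended to the remaining cells with zero sum and $|k|\le\ell'+3$. Order the cells so that the partial sums $s_i$ of $k$ obey the same bound. Giving $(s_i,-s_i)$ to the cells $(i,i+1)$, first for even and then for odd $i$, reduces the problem to disjoint pairs with opposite values.

Fix a balanced shear $\gamma$, supported outside $\cP_0$, which adds $T\sigma_1$ to $x_1$ when $\sigma$ is in a fixed cube. Here $T$ is a power of $2$ close to $C\ell'$. Cut that region into layers of thickness $T^{-3}$ in $\sigma_1$. If $h$ exchanges two layers at distance $k/T$, then $h\gamma^{-1}h\gamma$ lifts to $\deck^{\mp k}$ on them. Split the pairs into $C$ families of small volume. For one family, choose greedily enough disjoint pairs of layers for each value of $k$. Sort the cells into these layers, apply $h\gamma^{-1}h\gamma$, and sort them back. The permutations are done as in the previous step, and only $\gamma$ contributes more than $o(\ell)$ to the drift.
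\end{proof}

\subsection{Avoiding the exceptional set}

\begin{lemma}\label{lemm:dodge}
Let $\cK$ be a parcel disjoint from $\cP$, and $\Omega$ a neighborhood of it. There is a \emph{tolerance} $\delta>0$ with the following property. To each dyadic cube of parameters of side $s=2^{-C\ell}$ attach a union $E\subset F$ of dyadic cubes of side $s$, with $|E|\le\delta$. Then there is a program whose end map $D_z$ is supported in $\Omega$ and satisfies $D_z\cK\cap E=\varnothing$, for $z$ outside thin rims.
\end{lemma}

\begin{proof}
Pass to a generation so fine that $\Omega$ contains, for some $\varepsilon$, a neighborhood of each set $(\varepsilon\text{-neighborhood of }K_I)\times I$, and that the cells $I$ are small compared with their distance to $\cP$. The small cells meeting $\cC_I$ miss a proportion $c>0$ of $I$.

Divide $I$ into $M$ equal cubes. On a central part of each, of relative volume $1-c/4$, translate a neighborhood of $K_I$ in $\T^d$ by a random vector of size less than $\varepsilon/2$. Take these vectors independent and uniform. For a point $x\in K_I$, consider the proportion of $\sigma\in I$ which are central and for which $(x,\sigma)$ lands within $Cs$ of $E$. Its mean is less than $c/4$ if $\delta$ is small. By Hoeffding's inequality it exceeds $c/2$ with probability exponentially small in $M$. With $M$ proportional to $\ell$, a union bound gives one choice that works for an $s$-net of $K_I$ and all cubes of parameters. This shear does not depend on $z$ and has $C^1$ norm $O(\ell^{1/7})$, so it is a remainder.

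By (T2), $K_I$ splits into pieces of diameter at most $s$ which are $s^C$-separated. For each piece and each cube of parameters, there is a permutation of the cells of side $s$ of $I$ sending those that meet $\cC_I$ to cells which the shear keeps off $E$. We perform these permutations before the shear.

To do so, choose a mesh $2^{-2^n}$ between two high powers of $s$. By Lemma \ref{lemm:perm} in $\T^7$, exchange the digits of $\sigma$ to be permuted with the last digits before this mesh. The permutations now act inside blocks much smaller than $s^{2C}$. They can therefore be cut off around each piece and each cube of parameters. Then undo the exchange. All this is exact on $\cC_I$. We treat the $2^7$ parity classes of cells $I$ in turn, so that they do not interfere.
\end{proof}

\section{Filling the torus}\label{sec:fill}

We prove Theorem \ref{theo:fill}, using Subsection \ref{sec:extension} and Section \ref{sec:programs}. The map $G$ is a limit of skew products over periodic maps of $Y=\T\times\T^2$, with fiber $F$. At each stage more of the fiber is occupied by copies of $K_0$. The added copies do not advance, nor does anything while corrections are made. Both delays are compensated by running elsewhere at a higher speed.

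\subsection{Stages}

A \emph{tray} is a copy of $K_0\times\Sigma'$, where $\Sigma'$ is a cylinder of the set of \emph{labels} $\Sigma\times\cC$. It is embedded in $F\setminus\{x_1=0\}$ by $\iota\times\Id$, followed by dyadic translations of finitely many clopen pieces. A \emph{cargo} is a finite family of disjoint trays of one generation. It is a parcel, and can be subdivided at will.

Trays of one generation are identified by keeping the point of $K_0$ and the remaining digits of the label. A lifted map sends a tray to another \emph{by $g_0^n$} if, under this identification, it is $g_0^n$ followed by $\deck^{w+\dots+w\circ g_0^{n-1}}$. By (T2), (T3) and Lemma \ref{lemm:ext}, any rearrangement of trays outside $\cP_j$, with $n=0$, is realized by a smooth isotopy supported off $\cP_j\cup\{x_1=0\}$.

\emph{Stage $j$} consists of the following data, with parameters $\phi,\delta>0$ and $r\in\mathbb N$.
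\begin{itemize}
\item[(a)] A map $G(y,x)=(Sy,\Psi_yx)$. Here $S=HR_\alpha H^{-1}$, where $R_\alpha$ rotates the first factor of $Y$ and has order $q$. The smooth conservative map $H$ is the identity on $\Pi=\T\times(\text{centered disc of area }\phi)$. Each $\Psi_y$ is the end map of a regular balanced isotopy $V_y$. It is smooth in $y$, vanishes on $\cP_j$, and is zero for $y\in\Pi$.
\item[(b)] A cargo outside $\cP_j$, made of \emph{main} and \emph{reserve} trays, a permutation $\pi$ of order $D$ of the main trays, and \emph{speeds}. Reserve trays are fixed by $\pi$ and have speed $2$. Along the cycles of main trays the speed is $1$, except for consecutive pairs of speeds $0,2$.
\item[(c)] Finite disjoint unions of boxes $A,A'\subset Y\setminus\Pi$, whose first $q$ iterates are all disjoint, and an integer $q'\ge3q/2$. Over $A$, the map $\tilde G^q$ sends each tray of speed $m$ to its image under $\pi$ by $g_0^{mq}$. Over $A'$ it does so by $g_0^{mq'}$.
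\item[(d)] With $a=q|A|$ and $a'=q|A'|$, the numbers $1-a-a'-\phi$ and $a+a'q'/q-1$ lie in $(0,\delta)$.
\item[(e)] The numbers $1-|\text{cargo}|-|\cP_j|$ and $|\text{main}|+2|\text{reserve}|-1$ lie in $(0,|\cP_j|/8r)$.
\end{itemize}

For stage $0$ take $S=\Id$, $q=1$, $q'=2$, $\pi=\Id$, $\phi=1/100$, $r=1$, and trays in $K\times\cC$. Let $V_y$ consist of four copies of the isotopy of the tame model, multiplied by cut-off functions of $(y,\sigma)$ which activate the required number of copies. Since $|K||\cC|>0.98$, the volumes can be adjusted to satisfy (d) and (e), for any $\delta$.

\begin{proposition}\label{prop:step}
Consider a stage with $\delta\le\phi/C$. Let $\Lambda\ge\Delta\ge1$ bound the lengths and the drifts of the $V_y$, respectively. Assume $(1-2\phi)q'/q\ge3/2$. There is a next stage in which $\phi$, and then $\delta$ and $1/r$, are as small as we wish, and such that:
\begin{enumerate}
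\item $q$ and $D$ are distinct large primes, $\pi$ is a single cycle, and $q'/q$ has decreased by a factor no worse than $1-2\phi_j$;
\item $S$ has been composed with the end map of an arbitrarily short isotopy;
\item in terms of the old parameters, $V$ has changed by at most $C\phi^{-2}(\delta+1/r)\Lambda$ in $C^1(Y\times F)$, and its drift by at most $C\phi^{-1}(\delta+1/r)\Delta$.
\end{enumerate}
\end{proposition}

\subsection{The inductive step}

We prove Proposition \ref{prop:step}. Unindexed symbols refer to stage $j$. \emph{Tiny} means small compared with the parameters of stage $j+1$. The new period $Q$ is chosen last, and $O(\cdot)$, $o(\cdot)$ refer to $Q\to\infty$. Programs vanish on $\cP_{j+1}$ and use
\[\ell=C\Lambda(\delta+1/r)Q,\qquad\ell'=C\Delta(\delta+1/r)Q.\]

\paragraph{Step 1: the trays.}
Discard reserve trays until the second number in (e) is tiny but positive. The trays that remain are \emph{running}, and $\cK$ is their union. The set $U=F\setminus(\cK\cup\cP_j)$ has volume less than $|\cP_j|/4r$.

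Fill all but a tiny part of $F\setminus(\cK\cup\cP_{j+1})$ with \emph{new} trays. This is possible because a totally disconnected compact set splits into clopen pieces contained in slightly enlarged grid cubes, of total volume close to its own. By (e), there are fewer new trays than reserve trays.

Choose a neighborhood $\Omega_1$ of the new trays with closure disjoint from $\cK$, and then $\delta_1$ much smaller than its tolerance in Lemma \ref{lemm:dodge}. Choose a finite union $U^+\subset U$ of disjoint cubes with $|U\setminus U^+|<\delta_1$. In the interior of $\cP_j\setminus\cP_{j+1}$ place disjoint copies $U_1,\dots,U_r$ of these cubes, and further cubes $U_0$ covering all but $\delta_1$ of the rest. All cubes avoid $\{x_1=0\}$. Lemma \ref{lemm:ext} gives fixed isotopies $E_i$ which exchange $U^+$ and $U_i$, and fix $\cK$ and the other cubes. Finally choose a closed neighborhood $\Omega_2$ of $\cK$ disjoint from $\Omega_1\cup U^+\cup\cP_j$.

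\paragraph{Step 2: the timetable.}
By (d) there are rationals $a_0<a$ and $a_0'<a'$ with $a_0+a_0'q'/q=1$ and $\phi<1-a_0-a_0'<\phi+2\delta$. Divide a circle of length $1$ into rational intervals, in the cyclic order
\[\text{hall 1},\quad\text{rounds},\quad\text{hall 2},\quad\text{wild interval},\quad\text{hall 3}.\]
Short \emph{pauses} separate consecutive intervals, except at the ends of the wild one. Time $0$ lies in the pause before hall 1. Each hall has length close to $(\phi-\delta)/3$. The pauses have total length less than $\delta/2$, and the wild interval has length less than $3\delta$.

Rounds are \emph{normal}, of total length $a_0$, or \emph{fast}, of total length $a_0'$. Count time at rate $1$ in normal rounds, $q'/q$ in fast ones and $0$ elsewhere. Order and subdivide the rounds so that this count equals the elapsed time at the start of each normal round. It also does at time $1$. Group the rounds into $r$ consecutive groups of length at most $2/r$.

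Subdivide the boxes of $A$, with negligible loss, so that all their iterates have diameter less than $2^{-j}$. Assign each normal round to a box of $A$ and each fast round to a box of $A'$. The rounds assigned to a box must have total length less than $q$ times its volume.

\paragraph{Step 3: the base.}
Identify $Y/S$ with $\T\times\T^2\ni(\theta,\zeta)$, with normalized volume. Choose $\Pi_{j+1}\subset\Pi$ very thin. Outside its disc choose disjoint smooth discs $B,B'\subset\T^2$ such that
\[1-|B|-|B'|-\phi_{j+1}\qquad\text{and}\qquad|B|+|B'|(a_0+a_0')q'/q-1\]
are tiny and positive. Then $B'$ is very small. Let $B_+,B'_+$ be slightly larger discs.

Shorten the intervals of the timetable very slightly, leaving \emph{junctions} between them. Lemma \ref{lemm:ext} gives a change of coordinates of $Y/S$, trivial near $\Pi_{j+1}$, which places the tubes $\T\times B_+$ and $\T\times B'_+$ as follows.
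\begin{itemize}
\item Over a round, the first tube lies in the assigned box and the second in boxes of $A'$. We prescribe homotopy classes so that the lifts of the tubes to $Y$, started at time $0$, pass through $A\cup A'$ itself rather than one of its iterates.
\item Over a hall, the tubes cross radially a shell $\T\times(\text{annulus})\subset\Pi$, whose area coordinate is an affine function of $\theta$. The three shells are disjoint.
\item Over a pause, they lie in $\Pi$, outside the shells.
\end{itemize}
Given this choice, we modify it inside each pause by Lemma \ref{lemm:ext}, so that over three short subintervals, called \emph{slices}, the tubes become very long and thin. If $t\in[0,1]$ is the normalized variable $\theta$ of a slice, its gradient $|\nabla t|$ for the metric of $Y$ is then as small as we wish.

We now make the orbits cross the junctions quickly. Write $\alpha=p/q$, and let $Q$ be a large prime with $pQ\equiv-1\bmod q$. Let $Q^*=Q-O(1)$ be such that $Q^*$ times any endpoint of the timetable is a multiple of $Dq$. Put $\tau=Q^{-0.55}$. Choose a function $s(\theta)$ of mean $1$, bounded in $C^\infty$, with $\tau\le s\le1+\varepsilon$ for a small fixed $\varepsilon$. It equals $\tau$ near the junctions adjacent to pauses, and $1$ on the slices and on the halls away from their ends. We adjust it so that $\int_0^\theta s$ reaches $Q^*/Q$ times each endpoint of a round at a point where $s=\tau$ and the tubes are still in their boxes.

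Identify $B_+$ with a round disc, and let $m=\pi|\zeta|^2$ and $b=|B|$. Define a function $E(\theta,m)$ by
\[m=M(\theta,E):=\gamma(E)+(E-\gamma(E))\,s(\theta).\]
Here $\gamma(E)\le E$ is smooth, vanishes up to $b$, equals $e^{-1/(E-b)}$ just after $b$, has positive derivative from there on, and equals $E$ near $|B_+|$. Let $X$ be the field $\dot\theta=E_m$, $\dot m=-E_\theta$. Define it likewise on $\T\times B'_+$, and put $X=\partial_\theta$ elsewhere. It preserves volume, and all its orbits have period $\int M_E\,d\theta=1$. So it is smoothly conjugate to $\partial_\theta$ by a conservative map. On the tube $E\le b$ we have $\dot\theta=1/s$ and $\zeta=\sqrt s\,\zeta_0$.

We claim that $\|X\|_{C^1}=O(\tau^{-7/4})=o(Q)$. Since $s>0$ has bounded second derivative, $|s'|=O(\sqrt s)$. This gives the bound $\tau^{-3/2}$ for $E\le b$. The only other singular region is just above $b$. There, with $\mu=M_E\asymp\gamma'+s$, we have $\tau\le s\lesssim m\lesssim\mu$, $|M_\theta|+|M_{\theta E}|\lesssim\sqrt s$ and $|M_{EE}|\lesssim\mu^{3/4}$. Implicit differentiation yields
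\[|E_\theta|\lesssim\mu^{-1/2},\quad|E_{mm}|\lesssim\mu^{-9/4},\quad|E_{m\theta}|\lesssim\mu^{-7/4},\quad|E_{\theta\theta}|\lesssim\mu^{-5/4}.\]
The entries of $DX$ are bounded by $|E_{m\theta}|$, $\sqrt m\,|E_{mm}|$, $|E_\theta|/m$ and $|E_{\theta\theta}|/\sqrt m$, whence the claim.

Lift $X$ to $Y$. The map $S\exp(X/Q)$ is conjugate to $R_{\alpha+1/qQ}$, which has order $Q$. Conjugate it by $\exp(X'/Q)$, where $X'$ is a divergence-free field, supported outside $\Pi$, which equals $-iX$ near $S^i(A\cup A')$ for $0\le i<q$. The result is $S_{j+1}$, and it satisfies item 2. During a round it coincides with $S$, except at the last step of each old period. So (c) applies there exactly.

We parametrize the orbits in the two tubes $E\le|B|$, $E\le|B'|$ by their starting point, at flow time $z_0q/Q$ on the chosen lift, with $z=(z_0,\zeta_0)\in[0,1)\times(B\sqcup B')$. A round lasts a multiple of $Dq$ steps. Hence it returns each running tray to itself, by $g_0^n$ for main trays and $g_0^{2n}$ for reserve trays, where $n$ is the count of Step 2.

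\paragraph{Step 4: skeletons and smoothing.}
To \emph{insert} an isotopy $X_{t,z}$ in a hall or slice $I$, we let the fiber over $y$ follow it from time $t(y)$ to time $t(y)+1/|I|Q$. Along an orbit these pieces compose to the whole isotopy.

The programs to be used in Step 6 have skeletons that are already determined. Insert them now, over the entire shells, where $t$ is a radial function with $|\nabla t|\le C/\phi$. This changes $V$ within the bounds of item 3. Since $\delta\le\phi/C$, the steps of the wild interval then have total length at most $\ell/10$ and total displacement at most $\ell'/10$. The same holds for the rounds of one group.

Put $\varepsilon=2^{-\ell}$ and let $V'$ be a fiberwise mollification of $V$ at scale $\varepsilon^3$. From the formula $V(x-h)-V(x)=\pm\dive\int_0^1h\wedge V(x-uh)\,du$ we get $V'-V=\dive\mathsf B$, where $\mathsf B$ is antisymmetric with $C^1$ norm $O(\varepsilon^3)$. Consider the set of $(t,y,x)$ visited by $\cK$ during the rounds. Let $\chi$ vanish within distance $\varepsilon$ of it and equal $1$ beyond $2\varepsilon$. Replace $V$ by
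\[V+\dive(\chi\mathsf B)=V+\chi(V'-V)+\mathsf B\nabla\chi .\]
This changes $V$ by $o(1)$ in $C^1$ and does not affect the motion of $\cK$ in the rounds. Where $\chi=1$, and in particular over the wild interval, the $C^5$ norm of $V$ is now at most $2^{C\ell}$.

\paragraph{Step 5: cancelling the junctions.}
The remaining insertions are confined to the tubes. We cut them off in $\zeta_0$, and replace $z_0$ by a smooth periodic function equal to it outside a short arc. This discards a tiny fixed set of parameters. The $C^1$ norm of such an insertion is at most
\begin{equation}\label{eq:insertion}
\frac{C|DX|}{|I|Q}+O\Big(\frac{|X|+|\partial_tX|+|\partial_{\zeta_0}X|}{Q}\Big)+C_*|\nabla t|\,|\partial_{z_0}X|,
\end{equation}
because $|\nabla z_0|\le Q|I||\nabla t|$. The constant $C_*$ depends only on the arc. So remainders of programs, inserted in halls, respect item 3.

The passage between a pause and a neighboring round or hall takes $T=O(\tau Q)=O(Q^{0.45})$ steps. Along it, the base points have derivative $O(1/\tau Q)$ in $z_0$ and $O(1)$ in $\zeta_0$. The reversed concatenation $X$ of the $T$ fiber isotopies therefore satisfies
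\[|X|+|DX|+|\partial_{\zeta_0}X|=O(T),\qquad|\partial_tX|=O(T^2)=o(Q),\qquad|\partial_{z_0}X|=O(1).\]
The last bound does not depend on the shape of the slices. So \eqref{eq:insertion} is as small as we wish for this $X$ in a slice.

In each pause, insert in the first slice the inverse of the incoming passage, and in the third the inverse of the outgoing one. All these passages are then cancelled exactly, on the whole fiber. In the pause following the $i$-th group, insert $E_i$ in the middle slice.

\paragraph{Step 6: the correction.}
Let $\Gamma_z$ be the fiber map from the end of hall 1 to the start of hall 2, and $\Gamma'_z$ the one from hall 2 to hall 3. Call a point \emph{regular} if, before and after each group, it lies in one of the cubes of $U^+,U_0,\dots,U_r$, at a small fixed distance from their boundaries. Rounds preserve $\cK$ and fix $\cP_j$, up to a collar of width $\varepsilon^3$. So the other points of $F\setminus(\cK\cup\cP_{j+1})$ have volume at most $Cr\delta_1$.

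A regular point spends at most one group outside $\cP_j$, since after group $i$ it is stored in $U_i$ for good. During that group its distance to the trajectories of $\cK$ stays above $2^{-\ell/2}$. It therefore sees only the mollified field.

Define $\Psi_z=\Gamma'_z\Gamma_z$ on the dyadic cubes of side $2^{-\ell}$ containing regular points, and $\Psi_z=\Gamma'_z$ on those meeting $\Omega_2$. This map is injective, with $C^4$ norm at most $2^{C\ell}$ and displacement at most $\ell'/2$. Both $\Gamma_z$ and $\Gamma'_z$ have zero mean displacement, since all isotopies are balanced. So does $\Gamma_z$ on $\cK$, since $w$ has zero mean. The displacement of $\Psi_z$ thus has integral $O(\delta_1Q)$, with a constant independent of $\delta_1$. After we remove from the domain a part of $\cP_j$ of volume $O(\delta_1Q/\ell')$, the hypotheses of Lemma \ref{lemm:approx} hold. The complement of the domain is still far below the tolerance of $\Omega_1$.

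Let $\hat\Psi_z$ be given by that lemma, with very high precision. Discard a tiny set of parameters, so that its exceptional set is below the tolerances of $\Omega_1$ and $\Omega_2$ for each remaining $z$. Lemma \ref{lemm:dodge} gives $D^1_z$, supported in $\Omega_1$, and $D^2_z$, supported in $\Omega_2$. They send the new trays and the running trays, respectively, into the set where $\hat\Psi_z=\Psi_z$. Insert $D^1_z$ in hall 1, $D^2_z$ in hall 2, and the three inverses in hall 3. The fiber map over one period is
\[(D^1_z)^{-1}(D^2_z)^{-1}\,\hat\Psi_z^{-1}\,\Gamma'_z\,D^2_z\,\Gamma_z\,D^1_z .\]
It is the identity on new trays and equals $\Gamma_z$ on running trays, lifts included.

\paragraph{Step 7: the next stage.}
For $\zeta_0\in B$, the old main trays have advanced by $g_0^{Q^*}$ and the reserve by $g_0^{2Q^*}$. We add the missing $g_0^{Q-Q^*}$ and $g_0^{2(Q-Q^*)}$ by a fixed isotopy at the end of hall 3. To construct it, subdivide the trays and treat them one at a time. Move the tray to its standard position over a small cube of $\sigma$'s free of cargo, apply the tame model cut off to this cube, and move it back.

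The new main trays are the old main ones, now of speed $1$, and pairs made of a new tray and a reserve tray. Leave out a tiny proportion of the former so that the total number is a large prime. Append a fixed isotopy permuting them cyclically. This gives (b), and (e) follows from Step 1.

Let $A_{j+1}$ and $A'_{j+1}$ be the unions of the parameter cubes that were not discarded, in the first and second tube. In the second tube the count is $(a_0+a_0')Q^*q'/q+Q-Q^*$. So (c), (d) and item 1 hold. This proves Proposition \ref{prop:step}.\qed

\subsection{The limit}

Iterate the proposition with $\phi_j\le2^{-j}/100$. From stage $1$ on, choose the parameters so that the changes in items 2 and 3 are less than $2^{-j}$. The maps $G_j$ converge in $C^1$ to the end map $G$ of a balanced isotopy of $\T^{d+10}$. The drift is at most $12$ at stage $0$, and the first step increases it by a constant depending only on $d$. This gives the required bound.

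Let $\cT_j$ be the set of points $G_j^i(y,x)$, where $0\le i<q_j$, $y\in A_j$, and $x$ lies in a tray of speed $1$. If $x$ has coordinate $k\in K_0$ and label $\varsigma$, put $k_j=g_0^ik$ and $o_j=(i,y,\varsigma)$. The pair $(k_j,o_j)$ is injective on $\cT_j$, its components are independent, and $k_j$ has law $\mu_0$.

Let $\cT'_{j+1}\subset\cT_{j+1}\cap\cT_j$ consist of the points in a normal round whose stage $j$ tray has speed $1$, both at the start of the round and at the start of the current old period. By (d) and (e) it has measure at least $1-C2^{-j}$. It is defined by a condition on $o_{j+1}$. On it, $o_j$ is a function of $o_{j+1}$. Also $k_{j+1}=k_j$ there, because the count of Step 2 equals the elapsed time and the speeds $0,2$ cancel in pairs. Finally $G_{j+1}=G_j$ on it, except when $i=q_j-1$.

By the Borel--Cantelli lemma, $k_j$ is almost everywhere eventually constant, and its limit $k$ satisfies $k\circ G=g_0\circ k$. The limits of $o_j$-measurable sets form an invariant $\sigma$-algebra. It is independent of $k$, and together with $k$ it generates. Let $\cR$ be the corresponding factor, so that $G\cong g_0\times\cR$. All identities hold for the lifts, so the isomorphism lifts as stated.

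Let $\xi_j\in\Z/D_jq_j\Z$ be $i$ plus $q_j$ times the rank of the tray in the cycle $\pi_j$. Up to a change on a set of measure $C2^{-j}$, it is a function on $\cR$. It increases by one at each step during the normal rounds of stage $j+1$, and these are as long as we please compared with $\Theta(D_jq_j)$. With probability close to $1$, $\xi_{j'}$ for large $j'$ determines the base point up to $2^{1-j'}$ and many digits of the label, hence $o_j$ with high precision. So $\cR$ is $\Theta$-cyclic, and Theorem \ref{theo:fill} is proved.\qed

\section{Proofs of the main theorem and its corollary}\label{sec:proofs}

We use Subsection \ref{sec:ergodic}. The zero entropy factors $O$ and $\cR$ are removed by exchanging the roles of the commuting maps $\tilde G$ and $\deck$.

\begin{lemma}\label{lemm:time}
Let $G$ be as in Theorem \ref{theo:fill}, acting on $\T^n$ with drift at most $\Delta$, and let $\kappa>2\Delta+2$ be an integer. The special transformation over $g_0\times\cR$ with roof $\kappa+w$ is isomorphic to a Lebesgue-preserving $C^1$ diffeomorphism of $\T^n$.
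\end{lemma}

\begin{proof}
The map $\Gamma=\deck^\kappa\tilde G$ increases $x_1$ by at least $1$. By the last statement of Theorem \ref{theo:fill}, $\deck^{-1}$ acts on $(\R\times\T^{n-1})/\Gamma$ as the special transformation. It suffices to conjugate $\Gamma$ to $\deck^\kappa$ by a volume-preserving $C^1$ diffeomorphism.

The field $V$ of the isotopy is balanced and divergence-free, so $V^1$ has zero mean on each slice $\{x_1=c\}$. Let $\chi(x_1)\in[0,1]$ equal $0$ near $-\infty$ and $1$ near $+\infty$. The field $\chi V-\chi'\nabla\triangle^{-1}V^1$, with gradient and Laplacian taken in the slices, is $C^1$ and divergence-free. Let $\Gamma'$ be its end map followed by $\deck^\kappa$. It increases $x_1$ by at least $1$, and equals $\deck^\kappa$ near $-\infty$ and $\Gamma$ near $+\infty$. The sequence $\Gamma^{-i}\Gamma'^{2i}\deck^{-\kappa i}$ is therefore locally eventually constant, and so is its inverse. The limit is the required conjugacy.
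\end{proof}

\begin{lemma}\label{lemm:bernoulli}
Given $\kappa\ge2$, there is a function $\Theta$ with the following property. Let $I$ be an i.i.d.\ process including the two coins, $O$ an odometer and $\cR$ a $\Theta$-cyclic automorphism. Then $\cR$ has zero entropy, and the special transformation over $I\times O\times\cR$ with roof $\kappa+w$ is Bernoulli.
\end{lemma}

\begin{proof}
The special transformation over the product of the coins and the rotation of $\Z/p\Z$ is an irreducible Markov chain. It is aperiodic, having cycles of lengths $p\kappa$ and $p\kappa+1$. Choose $\Theta(p)\ge p$ such that, for every modulus up to $p\cdot p!$, two copies of this chain meet before time $\Theta(p)/p$ with probability at least $1-1/p$, from any starting states.

Since $\Theta(p)\ge p$, the entropy of $\cR$ is zero. Combine $\xi_j$ with the largest cyclic factor of $O$ whose order divides $j!$. We get cyclic variables $\xi'_j$ which approximate every set of $O\times\cR$, and which increase by one for $\Theta(p_j)$ steps with probability tending to $1$.

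Take a finite partition depending on the height, the current symbol of $I$ and the point of $O\times\cR$. Condition on the whole past, this point included. For most pairs of pasts, the next $\Theta(p_j)$ steps can be coupled so that the heights, the symbols of $I$ and $\xi'_j$ agree after the meeting time. The two names then agree at most times. The partition is thus very weak Bernoulli. An increasing sequence of such partitions generates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $X$ be ergodic with entropy $h\in(0,\infty)$. Let $\Delta$ be the bound of Theorem \ref{theo:fill} for $d=15$, and fix an integer $\kappa>\max(2\Delta+2,7/h)$. By (E1), $X$ is the product of a Bernoulli shift and a system $(Z,T_Z)$ of entropy at most $1/\kappa$.

Let $W$ be the skew product over the two coins which applies $T_Z^{\kappa+w}$. The special transformation over $W$ with roof $\kappa+w$ is the product of $Z$ and a mixing Markov chain. So $W$ is ergodic, and by Abramov's formula its entropy is $2+\kappa h(Z)\le3$.

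Apply Theorem \ref{theo:cantor}, then Theorem \ref{theo:fill} with the function $\Theta$ of Lemma \ref{lemm:bernoulli}, then Lemma \ref{lemm:time}. We obtain a Lebesgue-preserving $C^1$ diffeomorphism $f_1$ of $\T^{25}$ with entropy at most $7/\kappa<h$.

The map $f_1$ is a factor of the special transformation over $W\times I\times O\times\cR$. By Lemma \ref{lemm:bernoulli} the latter is the product of $Z$ and a Bernoulli shift. This factor contains the special transformation over $W$, hence contains $Z$. By (E3), $f_1$ is the product of $Z$ and a Bernoulli shift.

There is a smooth Lebesgue-preserving Anosov diffeomorphism $f_2$ of $\T^2$ with any prescribed positive metric entropy \cite{Erc}, and it is Bernoulli. Take this entropy to be $h-h(f_1)$. Then $f_1\times f_2$ and $X$ are both products of $Z$ with a Bernoulli shift of entropy $h-h(Z)$. They are isomorphic by Ornstein's theorem.
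\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:main}]
The first item combines Theorem \ref{theo:main} with Kushnirenko's theorem. For the second, apply Theorem \ref{theo:main} to the product of the given system with a Bernoulli shift of finite entropy. This product is ergodic, and its Pinsker factor is the given system.
\end{proof}

\end{document}
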